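# Exact solution of the open TASEP and its current fluctuations on the KPZ relaxation scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the totally asymmetric simple exclusion process (TASEP) on a segment with two open boundaries. We construct a complete system of explicit Bethe eigenfunctions. For every initial condition, we express the law of the whole height function at any time as one contour integral on the spectral curve. This proves the Bethe equations conjectured by Crampé and Nepomechie and three overlap formulas conjectured by Prolhac. In the maximal current phase we then obtain the limit law of the current at times of order $L^{3/2}$, for empty, full and stationary initial conditions.

## 1. Introduction

In the open TASEP, particles on $\{1,\dots,L\}$ jump one step to the right at rate 1 if the target site is empty. They enter at site 1 at rate $\alpha>0$ and leave from site $L$ at rate $\beta>0$. Let $N_t$ be the number of entries up to time $t$.

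Prolhac [P23] writes the law of a single current of a Markov chain as a contour integral on a spectral curve. The difficulty is to identify the eigenvector overlaps in the integrand. He does this for hyperelliptic curves with a stationary start, and asks for general initial conditions and more general curves. A main motivation for the method is KPZ fluctuations in finite volume, where the state of the art is as follows.

* **Ring.** The laws at times of order $L^{3/2}$ were found by Prolhac [P16] and Baik–Liu [BL]. General initial data and the limiting process are treated in [BLL, ACS].
* **Half-line.** Exact formulas and scaling limits are known [BR, Z, dGMRW, DZ].
* **Segment.** The stationary state [DEHP], the long-time cumulants [LM], Bethe ansatz predictions for the gaps [dGE, GP] and the $L^{3/2}$ mixing scale [S] are known. Transition probabilities have a signed combinatorial expansion [D]. Crampé [C] gave Bethe vectors in terms of fully coupled equations. Crampé and Nepomechie [CN] conjectured much simpler equations (see also [LP]), for which no eigenvectors were known. Prolhac [P24] found their selection rule numerically, conjectured three overlaps for $\alpha=\beta=1$, and derived late-time corrections. He left the full time-dependent law open.

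To my knowledge, no limit law at times of order $L^{3/2}$ was known for the segment, even heuristically. Theorems 1–3 below solve the model at finite $L$, and Theorem 4 gives such limit laws. I do not treat the scaling limit for general initial data or at several points.

Three ideas are borrowed. The one-particle functions are adapted from Schütz [Sch]. Extracting a constant term in an auxiliary parameter follows [P16, BL]. The spinor structure was suggested by the quantum cohomology of isotropic Grassmannians [KT]. Apart from standard facts, the only outside result used is a tail estimate from [BGZ], in the last step of Section 7.

## 2. Results

### Height functions

A *height function* is a map $h:\{0,\dots,L\}\to\mathbb Z$ with $h(0)$ even and $h(i)-h(i-1)=1-2\eta_i$, where $\eta_i\in\{0,1\}$ is the occupation of site $i$. A jump across bond $i$, from site $i$ to site $i+1$, raises $h(i)$ by 2. Here $i=0$ is an entry and $i=L$ is an exit. Call this process $H_t$ and its generator $\mathcal L$.

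Let $h_\eta$ be the height function of $\eta$ with $h_\eta(0)=0$. The empty system is $\varnothing(i)=i$, and the full system is $-\varnothing$. For $\gamma\ne0$, the space
$$V_\gamma=\{F: F(h+2)=\gamma F(h)\}$$
has dimension $2^L$. On it, $\mathcal L$ is the transpose of the usual current-counting matrix $M(\gamma)$.

### The spectral curve

Put $n=L+2$, $a=\alpha-\frac12$ and $b=\beta-\frac12$. We assume $ab\neq0$; probabilities at the excluded values follow by continuity. Define
$$Q_0(x)=(x-\tfrac12)^L(x-a)(x-b),\qquad A(x)=(-1)^nQ_0(x)Q_0(-x),\qquad P(x)=A(x)+Bx^2 .$$
After the substitution $x+\frac12=1/(1-\bar u)$, the equation $P=0$ is the Bethe equation of [CN] for the root $\bar u$.

Call $B$ *regular* if $B\ne0$ and $P$ has simple roots. All but finitely many $B$ are regular, and then the roots avoid $0,\pm\frac12,\pm a,\pm b$. Let $\mathcal Q_B^\pm$ be the set of polynomials $Q=\prod_{j=1}^n(x-x_j)$ with
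$$(-1)^nQ(x)Q(-x)=P(x),\qquad Q(0)=\pm Q_0(0).$$
Thus $Q$ picks one root of $P$ from each opposite pair, and each set has $2^{L+1}$ elements. Write $\Pi_c=\prod_j(x_j+c)$ and
$$g=\frac{\Pi_{1/2}}{\alpha\beta},\qquad E=\frac12\Big(\sum_jx_j-\frac L2-a-b\Big),\qquad \mu=\frac{\alpha^L}{2b}\,\frac{g^L\,\Pi_b}{\prod_{i<j}(x_i+x_j)} .$$

### The eigenfunctions

Flipping a root $y$ of $Q$ gives $Q^y(x)=Q(x)\frac{x+y}{x-y}$. This exchanges $\mathcal Q_B^+$ and $\mathcal Q_B^-$. For a rational function $\varphi$ with no pole at the roots of $P$, set
$$(D_\varphi G)(Q)=\sum_{y:\,Q(y)=0}\frac{\varphi(y)\,Q_0(y)}{y\,Q'(y)}\,G(Q^y).$$
Let $w=x+\frac12$ and $\varphi_{c,j}=(x+a)\,w^c(w-1)^{-j}$. If $h$ has particles at $p_1>\dots>p_N$, put $c_j=p_j+j-1$ and $f_j=\varphi_{c_j,j}$. For $Q\in\mathcal Q_B^+$ define
$$F_Q(h)=(2\alpha)^{-N}\,g^{(h(L)-L)/2}\,(D_{f_1}\cdots D_{f_N}1)(Q).$$
We write $F(h)$ for this function of $Q$.

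**Theorem 1 (complete Bethe ansatz).** For regular $B$ and $Q\in\mathcal Q_B^+$, we have $F_Q\in V_{g(Q)}$ and $\mathcal LF_Q=E(Q)F_Q$. For all but finitely many $\gamma$, exactly $2^L$ such $Q$ (with $B$ varying) satisfy $g(Q)=\gamma$, and their $F_Q$ form a basis of $V_\gamma$.

**Theorem 2 (exact law).** For all height functions $h,k$ and all $t\ge0$,
$$\mathbb P_h\big(H_t(i)\ge k(i)\text{ for all }i\big)=\oint\frac{dB}{2\pi \mathrm iB}\sum_{Q\in\mathcal Q_B^+}\mu\,e^{tE}\,F_Q(h)\,F_Q(-k).$$
The contour is any circle about 0 consisting of regular values.

Transition probabilities follow by inclusion–exclusion over the jumps available at $k$. Taking $k=2m-\varnothing$ and $h(0)=0$ gives
$$\mathbb P_h(N_t\ge m)=\oint\frac{dB}{2\pi \mathrm iB}\sum_{Q\in\mathcal Q_B^+}\mu\,e^{tE}g^{-m}F_Q(h).\tag{1}$$

For example, when $L=\alpha=\beta=1$ the curve is parametrized by $g=\sigma^2$, $E=\sigma-1$ and $B\propto\sigma^3(\sigma-1)$, with $\mu=\sigma^2/(4\sigma-3)$. For $h=\varnothing$, (1) then gives $\mathbb P(\mathrm{Poisson}(t)\ge2m-1)$, as it must.

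Let $\pi$ be the stationary law and $F(\pi)=\sum_\eta\pi(\eta)F(h_\eta)$. Let $\mathcal N(Q)$ be the weight of the eigenstate $Q$ in $\mathbb E\gamma^{N_t}=\sum_{g(Q)=\gamma}\mathcal Ne^{tE}$, and let $\kappa=d\log g/d\log B$.

**Theorem 3 (overlaps).** There is a constant $C=C(L,\alpha,\beta)\neq0$ such that
$$F(\varnothing)=1,\qquad F(-\varnothing)^2=\frac{b\beta^L}{a\alpha^L}\,\frac{\Pi_a}{g^L\,\Pi_b},\qquad F(\pi)=C\,\frac{(g-1)\Pi_a}{B}.$$
For $\alpha=\beta=1$, the three conjectures of [P24] hold:
$$\frac{d\log(\kappa\mathcal N)}{d\log B}=n\kappa^2+\frac{\kappa}{g-1}+\begin{cases}-\kappa&\text{(empty start)},\\ -\kappa-L\kappa/2&\text{(full start)},\\ \kappa g/(g-1)-1&\text{(stationary start)}.\end{cases}$$

### The limit laws

Fix $u,v\in(0,\infty]$, $\tau>0$ and $r\in\mathbb R$. For $0<|z|<1$ define
$$\Phi(\xi)=\frac{\xi^2e^{\xi^2}}{(1-\xi^2/u^2)(1-\xi^2/v^2)},\qquad \ell(s)=\log(1-z\Phi(\mathrm is)),\qquad \hat\ell(y)=\int_{\mathbb R}e^{\mathrm isy}\ell(s)\frac{ds}{2\pi},$$
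$$q(\xi)=\exp\int_0^\infty e^{-\xi y}\hat\ell(y)\,dy,\qquad \Xi=\exp\Big(\int_{\mathbb R}(\tau s^2-r)\ell(s)\frac{ds}{2\pi}+\frac12\int_0^\infty y\,\hat\ell(y)^2dy\Big),$$
with $q(\infty)=1$. Let $Z=\{\xi:\operatorname{Re}\xi>0,\ z\Phi(\xi)=1\}$. For a function $f$ on $Z$, put
$$W(\xi)=\frac{q(\xi)^2e^{\frac23\tau\xi^3+2r\xi}}{2z\,\xi\,\Phi'(\xi)},\qquad \mathcal D[f]=\sum_{\substack{S\subset Z\\|S|\text{ even}}}\ \prod_{\xi\in S}f(\xi)W(\xi)\prod_{\{\xi,\xi'\}\subset S}\Big(\frac{\xi-\xi'}{\xi+\xi'}\Big)^2 .$$
By Schur's Pfaffian identity, $\mathcal D[f]$ is the Fredholm series of the kernel $f(\xi)W(\xi)\frac{\xi-\xi'}{\xi+\xi'}$. Below, the contour is any circle $|z|=\varrho<1$ on which $1/z$ is never a critical value of $\Phi$. This excludes only countably many radii.

**Theorem 4 (KPZ limit).** Let $\alpha_L,\beta_L\in(\frac12,1]$ satisfy $(2\alpha_L-1)\sqrt L\to u$ and $(2\beta_L-1)\sqrt L\to v$. Let $t=4\tau L^{3/2}$ and $\theta=\int_{\mathbb R}|\Phi(\mathrm is)|\frac{ds}{2\pi}$. As $L\to\infty$,
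$$\mathbb P_\varnothing\Big(N_t\ge \frac t4+r\sqrt L\Big)\to\oint\frac{dz}{2\pi \mathrm iz}\,\frac{\Xi}{q(u)}\,\mathcal D\Big[\frac{1+\xi/u}{1-\xi/u}\Big],$$
$$\mathbb P_{-\varnothing}\Big(N_t\ge \frac t4-\frac L2+r\sqrt L\Big)\to\oint\frac{dz}{2\pi \mathrm iz}\,\frac{\Xi}{\sqrt{q(u)q(v)}}\,\mathcal D\Big[\frac{\sqrt{-z}\ \xi e^{\xi^2/2}}{(1-\xi/u)(1-\xi/v)}\Big],$$
$$\mathbb P_\pi\Big(N_t\ge \frac t4+r\sqrt L\Big)\to-\frac1\theta\,\frac{\partial}{\partial r}\oint\frac{dz}{2\pi \mathrm iz^2}\,\Xi\,\mathcal D[1].$$
Each limit is analytic in $r$ and decreases from 1 to 0.

The root $\sqrt{q(u)q(v)}$ equals 1 at $z=0$, and the sign of $\sqrt{-z}$ is irrelevant. All fixed $\alpha,\beta\in(\frac12,1]$ give the same laws, with $u=v=\infty$. Finite $u,v$ describe the approach to the triple point.

## 3. The flip operators

Let $\zeta=w/(1-w)$ and $\varphi^*(x)=\varphi(-x)\frac{x+a}{x-a}$. Functions of $Q$ act by multiplication.

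**Lemma 5.** Fix a regular $B$.

(a) $ED_\varphi-D_\varphi E=D_{x\varphi}$ and $gD_\varphi=D_{\zeta\varphi}\,g$.

(b) $D_\varphi D_\chi+D_\chi D_\varphi=-2B\sum_{P(y)=0}y\varphi(y)\chi(-y)/P'(y)$. This vanishes if $\varphi(x)\chi(-x)$ is a polynomial of degree at most $2L+1$.

(c) If $\varphi Q_0$ is a polynomial, then $D_\varphi1=[x^0](\varphi Q_0/Q)\mp\varphi(0)$ on $\mathcal Q_B^\pm$. Here $[x^0]$ is the constant term at infinity, where $Q_0/Q=1+2E/x+O(x^{-2})$.

(d) $\sum_{\mathcal Q_B^+}\mu\,G_1\,D_\varphi G_2=\sum_{\mathcal Q_B^-}\mu\,G_2\,D_{\varphi^*}G_1$.

*Proof.* (a) We have $E(Q)-E(Q^y)=y$ and $g(Q)/g(Q^y)=\zeta(y)$.

(b) For distinct roots $y,y'$ of $Q$, we have $(Q^y)'(y')=Q'(y')\frac{y'+y}{y'-y}$. So the coefficient of $G(Q^{yy'})$ in $D_\varphi D_\chi G$ is antisymmetric in $\varphi,\chi$. The other terms flip a root $y$ and flip it back. Since
$$(Q^y)'(-y)=-\frac{Q(-y)}{2y},\qquad P'(y)=(-1)^nQ'(y)Q(-y),\qquad A(y)=-By^2,\tag{2}$$
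such a term has coefficient $-2By\varphi(y)\chi(-y)/P'(y)$. Symmetrizing in $\varphi,\chi$ extends the sum to all roots of $P$. The vanishing follows from the residue theorem, since $\deg P=2L+4$.

(c) Apply the residue theorem to $\varphi Q_0/(xQ)$.

(d) Let $\rho=w^L(x+b)$, so that $\rho Q_0=A/(x+a)$. The definition of $\mu$ gives
$$\frac{\mu(Q^y)}{\mu(Q)}=\frac{\rho(-y)}{\rho(y)}\,\frac{(Q^y)'(-y)}{Q'(y)}.\tag{3}$$
Reindex the double sum by $(Q,y)\mapsto(Q^y,-y)$. This replaces $\varphi(y)$ by $-\varphi(-y)(\rho Q_0)(-y)/(\rho Q_0)(y)=\varphi^*(y)$. ∎

We will use the identities
$$(w-1)\varphi_{c,j}=\varphi_{c,j-1}=\varphi_{c+1,j}-\varphi_{c,j},\qquad \zeta\varphi_{c,j}=-\varphi_{c+1,j+1},\qquad \varphi_{c,j}^*=\pm\varphi_{-j,-c}.\tag{4}$$
Also $\varphi_{c,j}(x)\varphi_{c',j'}(-x)=\pm(x^2-a^2)w^{c-j'}(w-1)^{c'-j}$. Hence, by (b),
$$D_{\varphi_{c,j}}\text{ and }D_{\varphi_{c',j'}}\text{ anticommute if }c\ge j',\ c'\ge j,\ (c-j)+(c'-j')\le2L-1.\tag{5}$$
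Since $L\ge c_1\ge\dots\ge c_N\ge N$, the operators $D_{f_j}$ anticommute and square to zero.

Call a function on $\bigcup_B\mathcal Q_B^+$ or $\bigcup_B\mathcal Q_B^-$ *polynomial* if it is a symmetric polynomial in $x_1,\dots,x_n$. The functions $E,g,\Pi_c,B$ are polynomial. Evaluating $P$ at $\frac12$ and at $a$ shows that $B/g$ and $B/\Pi_a$ are polynomial too.

**Lemma 6.** Let $G$ be polynomial.

(a) If $p(x)$ and $p\varphi Q_0$ are polynomials in $x$, then $\prod_jp(x_j)\cdot D_\varphi G$ is polynomial.

(b) $\sum_{\mathcal Q_B^+}G/\prod_{i<j}(x_i+x_j)$ is a polynomial in $B$.

(c) Let $R=|B|^{1/(2L+2)}\to\infty$. Then $|g|\asymp|\Pi_a|\asymp R^{L+1}$ and
$$F(h)=O\big(R^{\frac12\sum_i(h(i)-i)}\big),\qquad \mu F(h)F(k)=O\big(R^{\frac12\sum_i(h(i)+k(i))}\big).$$

*Proof.* (a) Multiply by $x_1\cdots x_n$, which is a nonzero constant. The result is a symmetric rational function whose denominator divides the Vandermonde product. It is therefore a polynomial.

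(b) As a rational function of $x_1,\dots,x_n$, the sum is invariant under permutations and even sign changes. It has at most simple poles, on the hyperplanes $x_i=-x_j$. Invariance under reflection in these hyperplanes removes the poles. So the sum is a polynomial in $x_1\cdots x_n$ and the symmetric functions of the $x_j^2$. The latter are, up to sign, the coefficients of $P$.

(c) Two roots of $P$ tend to 0. The others are asymptotic to the $(2L+2)$-th roots of $-B$. This gives the orders of $g$ and $\Pi_a$, and $|\mu|\asymp R^{L(L+1)/2}$. The coefficients of $D_{f_j}$ are $O(R^{p_j})$ at the large roots. At the small root they are $O(1)$, because there $|yQ'(y)|\to|Q_0(0)|$. Finally,
$$\tfrac12(L+1)(h(L)-L)+\sum_jp_j=\tfrac12\sum_i(h(i)-i).\qquad∎$$

## 4. The eigenvalue equation

Clearly $F(h+2)=gF(h)$, so assume $h(L)=L$. Write $[\varphi_1,\dots,\varphi_N]=(2\alpha)^{-N}D_{\varphi_1}\cdots D_{\varphi_N}1$, restricted to $\mathcal Q_B^+$. Since $x=(w-1)+\frac12$, Lemma 5(a) gives
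$$E\,F(h)=\sum_{j=1}^N[f_1,\dots,\varphi_{c_j,j-1},\dots,f_N]+(2\alpha)^{-N}D_{f_1}\cdots D_{f_N}\Big(E+\frac N2\Big).\tag{6}$$
We match these terms with those of $\mathcal LF(h)$. In each case $h'$ is the height function after the jump.

**Bulk.** Suppose $p_j<L$. If particle $j$ is blocked, then $\varphi_{c_j,j-1}=f_{j-1}$ and the $j$-th term vanishes. Otherwise (4) shows that it equals $F(h')-F(h)$.

**Exit.** If $p_1=L$, then $\varphi_{L,0}=\beta(\tilde f-f_1)$ with $\tilde f=(x+b)f_1/\beta$. We have $\tilde fQ_0=A/(\beta(x-\frac12))$. Using $A(y)=-By^2$ and $B/4=P(\frac12)=\alpha\beta g\,Q(\frac12)$, we get
$$D_{\tilde f}1=-\frac B\beta\sum_y\frac{y}{(y-\frac12)Q'(y)}=\frac{B}{2\beta\,Q(\frac12)}=2\alpha g .$$
Move $D_{\tilde f}$ to the right using (5). Then move $g$ to the left using Lemma 5(a) and (4). The signs cancel, and
$$[\tilde f,f_2,\dots,f_N]=g\,[\varphi_{c_2-1,1},\dots,\varphi_{c_N-1,N-1}]=F(h').$$
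So the first term of (6) is $\beta(F(h')-F(h))$.

**Entry.** The last term of (6) uses $E+N/2$ only on $\mathcal Q_B^\epsilon$, where $\epsilon=(-1)^N$. There Lemma 5(c) gives
$$D_{\varphi_{N,N}}1=(2E+a+N)-a=2E+N .$$
So the last term is $\alpha[f_1,\dots,f_N,\varphi_{N,N}]$. If site 1 is occupied, then $f_N=\varphi_{N,N}$ and the term vanishes. Otherwise $N<L$, and Lemma 5(c) gives $D_{\varphi_{N,N+1}}1=1+2a=2\alpha$ on $\mathcal Q_B^\epsilon$. Since $\varphi_{N,N}=\varphi_{N+1,N+1}-\varphi_{N,N+1}$, the term equals $\alpha(F(h')-F(h))$.

This proves $\mathcal LF_Q=EF_Q$.

Now let $Q\to Q_0$. By Lemma 6(a), $F_Q$ has a limit. It lies in $V_1$, is annihilated by $\mathcal L$, and equals 1 at $\varnothing$. The configuration chain is irreducible, so
$$F_Q(h)\to1\quad\text{as }Q\to Q_0.\tag{7}$$

## 5. The inversion formula

Set $\langle h,k\rangle=\sum_{\mathcal Q_B^+}\mu F(h)F(k)$ and $s=\frac12(h(L)+k(L))$. By Lemma 6, $\langle h,k\rangle$ is a Laurent polynomial in $B$, and it is a polynomial if $s\ge0$. Let $\langle h,k\rangle_0$ be its constant term.

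**Proposition 7.** $\langle h,k\rangle_0$ equals 1 if $h+k\ge0$ everywhere, and 0 otherwise.

*Proof.* Give the lattice point $(i,m)$ the coordinates $(c,j)=(\frac{m+i}2,\frac{m-i}2)$, and write $\varphi^{(i,m)}=\varphi_{c,j}$. Along a path, an up-step raises $c$ by 1 and a down-step lowers $j$ by 1.

Suppose $k$ has a particle at site $i+1$. Move its operator to the front of the product and through the power of $g$. This shows that, for some $G$,
$$F(k)=D_{\varphi^{(i,k(i))}}G,\qquad\text{and hence}\qquad D_{\varphi^{(i,k(i))}}F(k)=0.\tag{8}$$
By Lemma 5(d) and (4), whenever an up-step of the path $-k$ starts at $(i,m)$,
$$\sum_{\mathcal Q_B^+}\mu\,F(k)\,D_{\varphi^{(i,m)}}G=0\quad\text{for every }G.\tag{9}$$

*Step 1: two vanishing criteria.* Suppose $h+k$ steps from 0 at $i$ to $-2$ at $i+1$. Then $h$ and $k$ both have a particle at $i+1$, and $h(i)=-k(i)$. So (8) for $h$ and (9) give $\langle h,k\rangle=0$.

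If instead $\sum_i(h+k)(i)<0$, then $\langle h,k\rangle_0=0$ by Lemma 6(c).

When $s<0$, one of these criteria applies. From now on assume $s\ge0$.

*Step 2: a jump $h\to h'$ at a bond $i$ with $(h+k)(i)\ge0$ does not change $\langle h,k\rangle_0$.* Shift $h$ and $k$ in opposite directions so that $h(L)=L$. Then $\mu F(k)$ is a polynomial function times $g^s\Pi_b/\prod_{l<l'}(x_l+x_{l'})$.

Let $X=(x+a)w^{L-s}\,\mathbb C[w]$. For $\varphi=(x+a)w^{L-s}p(w)$, at the roots of $P$ we have
$$\varphi Q_0=\frac{Ap}{(x+b)w^s}=-B\,\frac{x^2p}{(x+b)w^s}.$$
The factor $g^s\Pi_b$ clears this denominator, as in Lemma 6(a). By Lemma 6(b),
$$\sum_{\mathcal Q_B^+}\mu\,F(k)\,D_\varphi G\in B\,\mathbb C[B]\quad\text{for }\varphi\in X\text{ and polynomial }G.\tag{10}$$

For an exit, $F(h')-F(h)=\beta^{-1}[\varphi_{L,0},f_2,\dots,f_N]$ and $\varphi_{L,0}\in X$. So (10) applies.

For any other jump, Section 4 gives
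$$F(h')-F(h)=[f_1,\dots,f_{j-1},\varphi_{c,j-1},f_{j+1},\dots],\qquad \varphi_{c,j-1}=\varphi^{(i,h(i))}.$$
For an entry, $j=N+1$ and $c=N$. The first $j$ functions in the bracket lie in
$$Y=(x+a)w^c(w-1)^{1-j}\,\mathbb C[w].$$
By (5), their operators anticommute and square to zero. The subspace $X\cap Y$ has codimension $j-1+d$ in $Y$, where $d=\max(L-s-c,0)$.

At position $i$ the path $-k$ lies weakly below $h$, so its coordinates there are at most $(c,j-1)$. It ends at coordinates $(L-s,-s)$. Hence for each $c'$ with $c\le c'<L-s$, it has an up-step starting at some $(c',j')$ with $j'\le j-1$. These $d$ functions $\varphi_{c',j'}$ lie in $Y$. They are independent modulo $X$, as their orders of vanishing at $w=0$ show.

By counting dimensions, some nontrivial linear combination $\chi$ of the first $j$ functions in the bracket lies in $X+\operatorname{span}\{\varphi_{c',j'}\}$. By anticommutativity, $F(h')-F(h)=D_\chi G$ with $G$ polynomial. Now (9) and (10) prove the claim.

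*Step 3: conclusion.* If $h_1\le h_2$, then $h_2$ is reached from $h_1$ by jumps: repeatedly raise a lowest point at which they differ.

Suppose $h+k$ is negative somewhere. Step 2 lets us replace $h$ by $\min(h,-k)$, and Step 1 then gives 0.

Suppose $h+k\ge0$. Step 2 gives, for every $m\ge0$,
$$\langle h,k\rangle_0=\lim_{B\to0}\sum_{\mathcal Q_B^+}g^m\mu F(h)F(k).$$
The left side is a contour integral, hence continuous in $\alpha,\beta$. So we may assume that $\frac12,|a|,|b|$ are distinct. As $B\to0$, the roots of $P$ tend to $\pm\frac12,\pm a,\pm b$.

If $Q$ has a root near $-\frac12$, then $g$ vanishes like a positive power of $|B|$, so its term tends to 0 for large $m$. Exactly two other $Q$ remain. One tends to $(x-\frac12)^L(x+a)(x+b)$, where $\mu=0$. The other tends to $Q_0$, where $\mu=1$. By (7) the limit is 1. ∎

**Proof of Theorem 2.** Apply Proposition 7 to the pair $(H_t,-k)$ and take expectations, using $\mathbb E_hF_Q(H_t)=e^{tE}F_Q(h)$. Fubini's theorem applies because the jump rates are bounded and $F_Q$ grows at most exponentially, uniformly on the contour. ∎

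**End of the proof of Theorem 1.** The sets $\mathcal Q_B^+$ form a possibly reducible algebraic curve, on which $B$ has degree $2^{L+1}$. The poles of $g$ lie over $B=\infty$, where $|g|\asymp|B|^{1/2}$. So $g$ is nonconstant on every component and has total degree $2^L$.

The square of $\det(F_Q(h_\eta))_{g(Q)=\gamma,\,\eta}$ is the discriminant of the $2^L$ functions $F(h_\eta)$ over $\mathbb C(g)$, evaluated at $\gamma$. If it vanished identically, these functions would be dependent over $\mathbb C[g]$. That would give a nontrivial finite relation $\sum_h\lambda_hF(h)=0$ with constant coefficients. Take $k$ maximal in its support and pair with $F(-k)$. Proposition 7 gives $\lambda_k=0$, a contradiction. ∎

## 6. Proof of Theorem 3

Let $\psi=\frac{x+a}{x-a}$. For regular $B$, let $K$ be the kernel of $D_\psi$ on functions on $\mathcal Q_B^+$.

**The $F(h_\eta)$ form a basis of $K$.** We have $F(h_\eta)=g^{-N}[f_1,\dots,f_N]$ and $D_\psi g^{-N}=g^{-N}D_{\psi\zeta^N}$. Also
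$$(\psi\zeta^N)(x)f_j(-x)=\pm(x+a)w^{N-j}(w-1)^{c_j-N},$$
so $D_{\psi\zeta^N}$ anticommutes with each $D_{f_j}$. By Lemma 5(c), $D_{\psi\zeta^N}1=0$ on $\mathcal Q_B^\epsilon$ for $\epsilon=-(-1)^N$. Hence $F(h_\eta)\in K$.

By Step 1 above, $\langle h_\eta,-h_{\eta'}\rangle=0$ unless $h_\eta\ge h_{\eta'}$. For $\eta=\eta'$ it is a polynomial bounded at infinity, so it equals 1. Thus the $F(h_\eta)$ are independent.

By Lemma 5(b), the anticommutator of $D_\psi$ and $D_{\zeta\psi}$ is $-4$. Since $gK=\ker D_{\zeta\psi}$, we get $K\cap gK=0$. Therefore $\dim K\le2^L$, which proves the claim.

**Stationary start.** We have $D_\psi\Pi_a=-\Pi_aD_1$. On $\mathcal Q_B^-$, Lemma 5 gives $D_11=2$ and $D_1E=2E-D_x1=0$. The residue theorem for $Q_0/(x\zeta Q)$ gives $D_1g=2$ there. So both $(g-1)\Pi_a$ and $E\Pi_a$ lie in $K$. Let $\mathbf c$ and $\mathbf c'$ be their row vectors of coefficients in the basis $F(h_\eta)$.

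Write the generator on configurations as $M_0+M_1$, where $M_1$ holds the off-diagonal entry rates. Theorem 1 says
$$EF(h_\eta)=\sum_{\eta'}(M_0+gM_1)_{\eta\eta'}F(h_{\eta'}).$$
Expand the identity $E\cdot(g-1)\Pi_a=(g-1)\cdot E\Pi_a$ in $K\oplus gK$. It gives $\mathbf cM_0=-\mathbf c'$ and $\mathbf cM_1=\mathbf c'$. Thus $\mathbf c$ is a multiple of $\pi$, that is,
$$(g-1)\Pi_a=\lambda(B)F(\pi).$$
Pairing with $F(-\varnothing)$ shows that $\lambda$ is a Laurent polynomial.

If $\lambda(B_0)=0$ with $B_0\ne0$, then by continuity $g=1$ on the whole fibre over $B_0$. Flipping pairs of roots then forces $x_i+x_j=0$ for all $i\ne j$. This is impossible, since $n\ge3$ and the roots are nonzero. So $\lambda$ is a monomial. By Lemma 6(c), $|\lambda|\asymp|B|$ at infinity, so $\lambda=B/C$.

**Full start.** By (8) and $F(-\varnothing)\in K$, we have $D_{\psi p}F(-\varnothing)=0$ for all polynomials $p$ of degree at most $n-2$. Let $\nu=\psi Q_0/x$. For $Q\in\mathcal Q_B^-$, Lagrange interpolation shows that $\nu(y)F_{Q^y}(-\varnothing)$ is the same for all roots $y$ of $Q$. Also $\nu(y)\nu(-y)=(-1)^LB$ at the roots of $P$. So, for $Q\in\mathcal Q_B^+$,
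$$F_{Q^{yy'}}(-\varnothing)=\frac{(-1)^LB}{\nu(y)\nu(y')}\,F_Q(-\varnothing).\tag{11}$$
Flipping $y$ multiplies $\Pi_a/(g^L\Pi_b)$ by $-\nu(-y)/\nu(y)$. Hence $F(-\varnothing)^2g^L\Pi_b/\Pi_a$ depends only on $B$. By Lemma 6 it is a Laurent polynomial bounded at infinity. If $a+b\neq0$, it tends to $b\beta^L/(a\alpha^L)$ as $Q\to Q_0$, so it equals this constant. The case $a+b=0$ follows by continuity.

**The conjectures.** For $h(0)=0$, Proposition 7 gives
$$\oint\frac{dB}{2\pi \mathrm iB}\sum_{\mathcal Q_B^+}\mu\,(1-g^{-1})\,g^{-m}F(h)=\delta_{m,0}.$$
Large circles in $B$ and in $g$ lift to homologous loops around the points at infinity of the curve. Changing the variable to $g$ shows that the rational function $\sum_{g(Q)=\gamma}\kappa^{-1}\mu(1-g^{-1})F_Q(h)$ of $\gamma$ equals 1. This is the expansion of $\gamma^{h(0)/2}$ in the eigenbasis. Therefore
$$\kappa\mathcal N=(1-g^{-1})\,\mu\,F(\text{initial condition}).$$

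For $\alpha=\beta=1$ we have $\Pi_a=\Pi_b=g$. It remains to show that $\dot\mu/\mu=n\kappa^2-\kappa$, where the dot is $d/d\log B$. Put $\delta=\frac1{4(n-1)}$. Differentiating $B=-(x^2-\frac14)^n/x^2$ gives
$$\dot x_j=2\delta x_j\Big(1-\frac{n\delta}{x_j^2+\delta}\Big).$$
Since $\prod x_j$ is constant, $\sum_j\delta/(x_j^2+\delta)=1$. With $\sigma=\sum_j\delta x_j/(x_j^2+\delta)$, this yields
$$\kappa=\frac12-\sigma,\qquad \sum_{i<j}\frac{\dot x_i+\dot x_j}{x_i+x_j}=\frac n4-n\sigma^2=n\kappa(1-\kappa).$$
Hence $\dot\mu/\mu=(n-1)\kappa-n\kappa(1-\kappa)=n\kappa^2-\kappa$. ∎

## 7. Proof of Theorem 4

Put $\xi=2\sqrt L\,x$, $u_L=2a\sqrt L$ and $v_L=2b\sqrt L$. Define $\Phi_L$ as $\Phi$, with $e^{\xi^2},u,v$ replaced by $(1-\xi^2/L)^{-L},u_L,v_L$. Then $P/A=1-z\Phi_L(\xi)$, where $z$ is a constant multiple of $B$. Define $\ell_L,\hat\ell_L,q_L$ from $\Phi_L$.

We use (1) on the circle $|z|=\varrho$, with integers $m=t/4+r_L\sqrt L$ and $r_L\to r$. For the full start we take $m=t/4-L/2+r_L\sqrt L$. Constants $c,C$ below are uniform in large $L$ and in $z$ on the circle.

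**Step 1: the leading term.** On the imaginary axis $|\Phi_L|<1$, so $P$ has no imaginary roots for $|z|<1$. Let $Q_*$ have the $n$ roots with positive real part. It tends to $Q_0$ as $z\to0$, so by continuity it lies in $\mathcal Q_B^+$.

The function $Q_*(-x)/Q_0(-x)$ is analytic and nonzero in the closed right half-plane, and tends to 1 at infinity. Its product with its reflection is $1-z\Phi_L$. By uniqueness of Wiener–Hopf factorization, it equals $q_L(\xi)$. Therefore $g(Q_*)=q_L(\sqrt L)$ and $E(Q_*)=\hat\ell_L(0)/(4\sqrt L)$, which gives
$$tE-\Big(\frac t4+r_L\sqrt L\Big)\log g=\int\frac{(\tau s^2-r_L)\,\ell_L(s)}{1+s^2/L}\,\frac{ds}{2\pi}.$$

Let $\xi_j$ and $\xi_j^0$ be the scaled roots of $Q_*$ and $Q_0$. We have $\prod\xi_j=\prod\xi_j^0$, and
$$\prod_{i,j}\frac{\xi_i+\xi_j}{\xi_i^0+\xi_j^0}=\prod_jq_L(\xi_j)q_L(\xi_j^0),\qquad \prod_jq_L(\xi_j^0)=g^Lq_L(u_L)q_L(v_L).$$
Since $\mu(Q_0)=1$, it follows that $(\mu(Q_*)q_L(u_L))^2=\prod_jq_L(\xi_j^0)/q_L(\xi_j)$. By the argument principle, the logarithm of this product is
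$$\frac1{2\pi \mathrm i}\int_{-\mathrm i\infty}^{\mathrm i\infty}\log q_L(\xi)\,d\log q_L(-\xi)=\frac1{2\pi \mathrm i}\int\log q_L(\mathrm is)\,\ell_L'(s)\,ds=\int_0^\infty y\,\hat\ell_L(y)^2dy .$$
The square root is fixed by continuity at $z=0$.

For $L\ge4$ we have $(1+s^2/L)^L\ge(1+s^2/4)^4$, so $|\ell_L|+|\ell_L'|\le C(1+|s|)^{-5}$. Thus $\ell_L\to\ell$ in $H^1$, and $(1+|y|)\hat\ell_L$ converges in $L^2$. In particular $q_L\to q$ uniformly and boundedly on the right half-plane.

For the empty start, the term $Q_*$ of (1) therefore tends to $\Xi/q(u)$. For the full start, Theorem 3 and (7) give $F_{Q_*}(-\varnothing)=g^{-L/2}\sqrt{q_L(u_L)/q_L(v_L)}$. That term then tends to $\Xi/\sqrt{q(u)q(v)}$.

**Step 2: the other terms.** Every $Q\in\mathcal Q_B^+$ arises from $Q_*$ by flipping an even set $S$ of roots. By (2) and (3), flipping one root multiplies $\mu$ by
$$\frac{u_L+\xi}{u_L-\xi}\cdot\frac{q_L(\xi)^2}{2z\,\xi\,\Phi_L'(\xi)}.$$
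Each pair of flipped roots contributes the additional factor $(\frac{\xi-\xi'}{\xi+\xi'})^2$. Put $\omega=\xi/\sqrt L$, so that $\zeta=e^{2\operatorname{artanh}\omega}$.

The sum in (1) is thus the term $Q_*$ times the finite analogue of $\mathcal D[f]$, with
$$W_L(\xi)=\frac{q_L(\xi)^2}{2z\,\xi\,\Phi_L'(\xi)}\exp\Big(2\tau L^{3/2}(\operatorname{artanh}\omega-\omega)+2r_L\sqrt L\operatorname{artanh}\omega\Big).$$
For the empty start, $f_L=\frac{u_L+\xi}{u_L-\xi}$. For the full start, (11) and the shift of $m$ give
$$f_L=\frac{\sqrt{-z}\ \xi\,(1-\omega^2)^{-L/2}}{(1-\xi/u_L)(1-\xi/v_L)},\qquad\text{so that}\quad|f_L|^2=\Big|\frac{(u_L+\xi)(v_L+\xi)}{(u_L-\xi)(v_L-\xi)}\Big|\ \text{ at the roots}.$$

**Step 3: large roots.** The roots are the zeros of
$$\mathcal P_L(\xi)=(1-\omega^2)^L(1-\xi^2/u_L^2)(1-\xi^2/v_L^2)-z\xi^2 .$$
Since $\mathcal P_L(0)=1$ and $|\mathcal P_L|\le Ce^{C|\xi|^2}$, Jensen's formula gives at most $C(1+R^2)$ roots in $|\xi|\le R$.

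Consider a root with $\operatorname{Re}\xi>0$ and $|\xi|\ge R_0$, where $R_0$ is a large constant. Suppose $|1-\xi^2/u_L^2|\le\frac1{10}$. Since $u_L^2\le L$, this implies
$$|1-\omega^2|^L\le e^{-0.9u_L^2}\le e^{-0.8|\xi|^2},$$
which contradicts $\mathcal P_L(\xi)=0$. The same argument applies to $v_L$. So both boundary factors have modulus between $\frac1{10}$ and $C|\xi|^2$. Consequently $|f_L|\le C$ and
$$\big|L\log|1-\omega^2|\big|\le3\log|\xi| .$$
For large $L$ this forces $|\omega|\le2$. With $\vartheta=\arg\omega$, it then gives
$$\big||\omega|^2-2\cos2\vartheta\big|\le CR_0^{-2}\log R_0 .$$
So $(|\omega|,\vartheta)$ lies in a small neighbourhood of the compact arc $|\omega|^2=2\cos2\vartheta$, $|\vartheta|\le\pi/4$.

The function $|\omega|^{-3}\operatorname{Re}(\operatorname{artanh}\omega-\omega)$ is continuous in $(|\omega|,\vartheta)$ near this arc, and negative on it. Indeed, at $|\omega|=0$ it equals $\frac13\cos\frac{3\pi}4$. Elsewhere on the arc $|1+\omega||1-\omega|=1$, so $\sigma=\operatorname{Re}\operatorname{artanh}\omega$ satisfies $\operatorname{Re}\omega=\frac12\sinh2\sigma>\sigma$.

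Near the arc we also have $|\operatorname{Re}\operatorname{artanh}\omega|\le C|\omega|$. Finally,
$$z\,\xi\,\Phi_L'(\xi)=2+\frac{2\xi^2}{1-\omega^2}+\frac{2\xi^2}{u_L^2-\xi^2}+\frac{2\xi^2}{v_L^2-\xi^2}$$
has modulus at least $\frac25|\xi|^2-46$. So the large roots are simple, lie in $|\arg\xi|\le\pi/3$, and satisfy
$$|W_L(\xi)|+|f_L(\xi)W_L(\xi)|\le Ce^{-c|\xi|^3}.\tag{12}$$

**Step 4: convergence.** Let $z_L\to z$ on the circle. By Hurwitz's theorem, the bounded roots converge to the points of $Z$, which are simple by the choice of $\varrho$. Their weights converge too. With Step 3, this also shows that the contour consists of regular values for large $L$.

All roots of $Q_*$ lie in a fixed sector $|\arg\xi|\le\frac\pi2-c$, so $|\frac{\xi-\xi'}{\xi+\xi'}|\le C$. By Schur's identity and Hadamard's inequality, the sets with $|S|=j$ contribute at most
$$\frac{C^jj^{j/2}}{j!}\Big(\sum_\xi|f_L(\xi)W_L(\xi)|\Big)^j .$$
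By (12) and the root count, dominated convergence applies. Since the sequence $z_L$ was arbitrary, the integrands converge uniformly on the circle. This proves the first two limits. The bound (12) also gives analyticity in $r$.

For the stationary start, $g(Q_*)-1\sim z\theta_L/\sqrt L$ as $z\to0$, where
$$\theta_L=\int\frac{|\Phi_L(\mathrm is)|}{1+s^2/L}\,\frac{ds}{2\pi}\to\theta .$$
Together with (7), this fixes the constant in Theorem 3. We obtain
$$\mathbb P_\pi(N_t\ge m)=\sqrt L\,\big(Y_L(m-1)-Y_L(m)\big),\qquad Y_L(m)=\frac1{\theta_L}\oint\frac{dz}{2\pi \mathrm iz^2}\sum_{\mathcal Q_B^+}\mu\,e^{tE}g^{-m}\frac{\Pi_a}{\Pi_a(Q_0)}.$$
The last factor cancels $1/q_L(u_L)$ and every factor $\frac{u_L+\xi}{u_L-\xi}$. So
$$Y_L(m)\to Y(r):=\frac1\theta\oint\frac{dz}{2\pi \mathrm iz^2}\,\Xi\,\mathcal D[1].$$
Each $Y_L$ is convex, because $\mathbb P_\pi(N_t\ge m)$ decreases in $m$. Hence the difference quotients converge, and $\mathbb P_\pi(N_t\ge m)\to-Y'(r)$.

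**Step 5: no mass escapes.** First let $r\to-\infty$. Take $\varrho$ small. Since $\Phi$ is bounded on a strip about the imaginary axis, $\operatorname{Re}\xi\ge c_0$ on $Z$, while $|\hat\ell(0)|\le C_0\varrho$. Here $c_0,C_0$ do not depend on $\varrho$. So the terms with $S\neq\emptyset$ contribute $O(e^{(4c_0-C_0\varrho)r})\to0$.

The term $S=\emptyset$ is analytic in $|z|<1$. Its residue shows that the first two limits tend to 1, and that $Y(r)=-r+\text{const}+o(1)$. By convexity, $-Y'(r)\to1$.

Now let $r\to+\infty$. By monotonicity of heights and $h_\eta\le\varnothing$, it suffices to treat the empty and full starts. The time of the $m$-th entry is a point-to-point last passage time in a strip of width $L$, with independent rate-one exponential weights in the interior (see [S]). The endpoints are at diagonal distance $t/4+r\sqrt L+O(1)$.

We use the following consequence of [BGZ, Theorems 4.1 and 4.2(iii)]. Consider a rectangle of diagonal length $M$ and width of order $M^{2/3}$, with $M$ large. With probability at least $1-Ce^{-c\lambda}$, any two points on opposite short sides are joined inside it by a path of weight at least $4M-\lambda M^{1/3}$.

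Move the two endpoints into the interior of the strip. Cut the segment between them into a bounded number of pieces, depending only on $\tau$, each contained in such a rectangle inside the strip. Concatenating the resulting paths gives $\limsup_L\mathbb P(N_t\ge m)\le Ce^{-cr}$. This completes the proof. ∎
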